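# The Distortion of Metric Matching with Complete Rankings

Claude

*Autonomous unpublished manuscript*

**Abstract.** We consider a matching setting in which $n$ agents lie in an unknown metric space and each agent ranks all the others by distance. The goal is to pair up the agents at minimum total distance using only these rankings. To our knowledge, the best distortion previously known was the $O(n^{0.585})$ bound of the greedy algorithm. We give a deterministic polynomial-time mechanism with *constant* distortion, for both the roommates problem and its bipartite variant. The mechanism has two steps. It first aggregates the rankings into one representative metric, and then chooses a matching by looking only at that metric. As a consequence, one-sided matching, whose distortion is $\Omega(\log n)$ in general, has constant distortion once we know how the items rank one another.

## 1 Introduction

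A basic task in social choice is to form good pairs out of the preferences of the participants. Examples include assigning roommates, forming teams of two, and sending clients to facilities. Participants can usually say which of two partners they prefer, but not by how much. The *distortion* of Procaccia and Rosenschein (2006) measures what is lost by deciding from such ordinal information. In its metric version (Anshelevich et al., 2018), the hidden costs are distances.

Anshelevich and Sekar (2016) studied matching when every agent ranks all the others, and obtained small constant distortion for *maximizing* the total metric weight. Much less is known about *minimizing* the total distance. The natural mechanism repeatedly pairs two remaining agents who are each other's favorite. When distances are distinct this is the greedy algorithm, whose ratio is $\Theta(n^{\log_2(3/2)})$ (Reingold and Tarjan, 1981). The only general superconstant lower bound we know of is for one-sided matching, where agents rank items and the items report nothing. There, every mechanism has distortion $\Omega(\log n)$ (Anari et al., 2023). This leaves open whether the distortion must grow with $n$ when the rankings are complete.

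In this paper, we show that it need not. Our mechanism has parallels with the approach that Anshelevich, Filos-Ratsikas and Voudouris (2021) developed for distributed voting. They make the decision through representatives and charge the resulting detours by the triangle inequality, so that two steps with distortions $\alpha$ and $\beta$ compose to $\alpha+\beta+\alpha\beta$. They also show that it can help to choose a representative that is merely *acceptable*, meaning within a fixed factor of the best. We also charge detours by the triangle inequality, at every distance scale, and favoring current edges by a fixed factor keeps the losses from multiplying.

### 1.1 Our Contributions

Our main result is a deterministic polynomial-time ordinal mechanism with constant distortion in every metric space. Table 1 summarizes the bounds.

| Setting | Previous upper bound | This paper |
|---|---|---|
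| Roommates, complete rankings | $O(n^{0.585})$ | $\Theta(1)$ |
| Bipartite, complete rankings | $O(n^{0.585})$ | $\Theta(1)$ |
| One-sided, items rank the items | $O(n^{0.793})$* | $\Theta(1)$ |

*Table 1: The first two previous bounds come from the greedy algorithm. The bound marked (\*) is randomized and does not use the rankings of the items (Charikar et al., 2026). The previous bipartite bounds are for sides of equal size, while ours also allow unequal sides.*

The proof has three parts.

- A *composition theorem* reduces the problem to finding a representative metric and a matching that is robust in that metric (Section 3).
- The rankings alone determine one metric that represents all consistent metrics of bounded spread (Section 4.1).
- Every metric has a matching that stays near-optimal when the cost of each agent is capped, simultaneously for all slowly varying caps (Section 4.2).

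We settle the order of growth of the distortion, but not its exact value. Our upper bound is $4\cdot10^5$, which we have not optimized. Our lower bound, which also holds for randomized mechanisms, is $3-O(1/n)$.

### 1.2 Related Work

For an introduction to distortion, see the survey of Anshelevich, Filos-Ratsikas, Shah and Voudouris (2021).

For one-sided metric matching, Caragiannis et al. (2016) proved a randomized upper bound of $n$. Anari et al. (2023) gave a deterministic bound of $O(n^2)$, along with the lower bound mentioned above. Charikar et al. (2026) obtained $O(n^{\log_4 3})$, which can be derandomized at a polylogarithmic loss (Haqi and Oveis Gharan, 2026). Distortion $3$ is achievable on the line (Filos-Ratsikas et al., 2025), and also when the exact distances between items are known (Anshelevich and Zhu, 2018). Gkatzelis et al. (2026) study other combinations of information. With complete rankings, Ghassemi et al. (2026) study minimum spanning trees.

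Several of our tools have predecessors. We use the metrization lemma of Frink (1937), and our notion of representation is a form of quasisymmetry (Tukia and Väisälä, 1980). Writing a concave cost as a sum of truncations is standard in simultaneous optimization (Goel and Estrin, 2003), though our truncations must vary from point to point. Anari et al. (2023) also complete a partial matching by shortcutting alternating paths. Favoring current edges by a constant factor appears in the work of Emek et al. (2015) and Raghvendra (2016), where the distances are known.

## 2 Preliminaries

An instance consists of a set $X$ of $n\ge2$ points, a metric $\delta$ on $X$, and a set $R\subseteq X$ of *required* points. Distinct points may be at distance zero. We treat two variants together.

- **Roommates:** $n$ is even, $R=X$, and every pair of distinct points is *admissible*.
- **Bipartite:** $|R|\le n/2$, and a pair is *admissible* if exactly one of its points is in $R$.

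A *matching* is a set of disjoint admissible pairs, also called edges. A *solution* is a matching that covers $R$. We write $M(v)$ for the partner of $v$ in $M$.

Each $x\in X$ reports a strict ranking $\succ_x$ of $X$ with itself first. The metric is *consistent* with the rankings, meaning that $y\succ_x z$ implies $\delta(x,y)\le\delta(x,z)$. A metric is *positive* if distinct points have positive distance. Its *spread* is then the ratio between the largest and the smallest such distance.

### 2.1 Objectives

The social cost of a solution $M$ is
$$\mathrm{SC}(M\mid\delta)=\sum_{v\in R}\delta(v,M(v)).$$
We also use auxiliary objectives, defined with respect to a positive metric $\rho$ on $X$. For $f:X\to\mathbb R_{\ge0}$, let
$$\mathrm{cost}_f(M)=\sum_{v\in R}\min\{\rho(v,M(v)),\,f(v)\}.$$
A *cap* is a function $r:X\to\mathbb R_{\ge0}$ with $|r(x)-r(y)|\le\rho(x,y)/10$ for all $x,y$.

### 2.2 Distortion

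An ordinal mechanism maps the rankings to a solution $W$. It has distortion at most $\gamma$ if $\mathrm{SC}(W\mid\delta)\le\gamma\cdot\mathrm{SC}(P\mid\delta)$ for all rankings, all consistent metrics $\delta$, and all solutions $P$. For a randomized mechanism, the left side is replaced by its expectation.

## 3 A Composition Theorem

We first state what each of the two steps should guarantee. A positive metric $\rho$ *$\alpha$-represents* a positive metric $\delta$ if
$$\delta(x,z)\le\delta(x,y)\left(1+\alpha\,\frac{\rho(x,z)}{\rho(x,y)}\right)\qquad\text{for all }x,y,z\text{ with }x\ne y.\tag{1}$$
The two metrics need not be close. The condition says that, moving away from any point, $\delta$ grows at most a constant factor faster than $\rho$.

A solution $W$ is *$\beta$-robust* for $\rho$ if $\mathrm{cost}_r(W)\le\beta\cdot\mathrm{cost}_r(P)$ for every cap $r$ and every solution $P$.

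**Theorem 3.1.** *If $\rho$ $\alpha$-represents $\delta$ and $W$ is $\beta$-robust for $\rho$, then $\mathrm{SC}(W\mid\delta)\le(120\alpha+2)\beta\cdot\mathrm{SC}(P\mid\delta)$ for every solution $P$.*

*Proof.* We approximate $\delta$ by a weighted sum of capped copies of $\rho$. For $s\in\mathbb Z$, define
$$h_s(x)=\max_{u,v\in X}\Big\{\delta(u,v)-2^s\big(\rho(x,u)+\rho(x,v)\big)\Big\}.$$
Taking $u=v=x$ shows that $h_s\ge0$. The function $h_s$ is $2^{s+1}$-Lipschitz with respect to $\rho$. It is non-increasing in $s$, and it is zero for all large $s$.

Hence $g_s=h_{s-1}-h_s$ is non-negative and $3\cdot2^s$-Lipschitz, so $r_s=g_s/(30\cdot2^s)$ is a cap. Also, $\sum_{s>\sigma}g_s=h_\sigma$ for every integer $\sigma$. For $x\neq y$, let
$$F(x,y)=\sum_{s\in\mathbb Z}\min\{30\cdot2^s\rho(x,y),\,g_s(x)\}=\sum_{s\in\mathbb Z}30\cdot2^s\min\{\rho(x,y),\,r_s(x)\}.$$
We claim that
$$\delta(x,y)\le F(x,y)\le(120\alpha+2)\,\delta(x,y).\tag{2}$$

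For the first inequality, note that $h_\sigma(x)\ge\delta(x,y)-2^\sigma\rho(x,y)$ for every $\sigma$. Suppose that some $s$ satisfies $30\cdot2^s\rho(x,y)\le g_s(x)$, and let $\sigma$ be the largest such $s$. The terms with $s\ge\sigma$ give
$$F(x,y)\ge30\cdot2^\sigma\rho(x,y)+h_\sigma(x)\ge\delta(x,y).$$
If there is no such $s$, then $F(x,y)\ge h_\sigma(x)$ for every $\sigma$, and we let $\sigma\to-\infty$.

For the second inequality, choose $\sigma$ with $\alpha\delta(x,y)\le2^\sigma\rho(x,y)<2\alpha\delta(x,y)$. By the triangle inequality and (1), all $u,v$ satisfy
$$\delta(u,v)\le\delta(x,u)+\delta(x,v)\le2\delta(x,y)+2^\sigma\big(\rho(x,u)+\rho(x,v)\big).$$
Thus $h_\sigma(x)\le2\delta(x,y)$. Splitting the sum at $\sigma$, we obtain
$$F(x,y)\le30\cdot2^{\sigma+1}\rho(x,y)+h_\sigma(x)\le(120\alpha+2)\,\delta(x,y).$$

By (2) and robustness,
$$\mathrm{SC}(W\mid\delta)\le\sum_s30\cdot2^s\,\mathrm{cost}_{r_s}(W)\le\beta\sum_s30\cdot2^s\,\mathrm{cost}_{r_s}(P)\le(120\alpha+2)\beta\cdot\mathrm{SC}(P\mid\delta).\qquad\square$$

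## 4 Constant Distortion for General Metric Spaces

In this section we implement both steps with constant $\alpha$ and $\beta$.

### 4.1 Choosing the Representative Metric

For distinct $u,v$, let $B(u,v)$ consist of $v$ and all points that $u$ prefers to $v$, including $u$ itself. In every consistent metric, this ball has diameter at most $2\delta(u,v)$. We regard a pair as short if it takes many such doublings to get from the pair to a large ball.

Formally, a *chain from $\{x,y\}$* is a sequence $(u_0,v_0),\dots,(u_k,v_k)$ of ordered pairs of distinct points, with $k\ge0$, such that
$$\{u_0,v_0\}=\{x,y\}\qquad\text{and}\qquad u_{i+1},v_{i+1}\in B(u_i,v_i)\ \text{ for all }i<k.$$
Given an integer $\Lambda\ge2$, the *value* of this chain is $2^{-k}\Lambda^{|B(u_k,v_k)|}$.

> **$\Lambda$-Ball-Chains**
>
> 1. For $x\neq y$, let $q(x,y)$ be the largest value of a chain from $\{x,y\}$. Set $q(x,x)=0$.
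> 2. Output the shortest-path metric $\rho$ of the complete graph with edge lengths $q$.

The values $q(x,y)$ lie in $[\Lambda^2,\Lambda^n]$ and can be computed by breadth-first search over ordered pairs. To compare $\rho$ with $q$, we use the following classical result.

**Lemma 4.1** (Frink, 1937). *Let $q:X\times X\to\mathbb R_{\ge0}$ be symmetric and zero exactly on the diagonal, and suppose that $q(x,z)\le2\max\{q(x,y),q(y,z)\}$ for all $x,y,z$. Then $q(x_0,x_m)\le4\sum_{i=1}^m q(x_{i-1},x_i)$ for every sequence $x_0,\dots,x_m$.*

**Theorem 4.2.** *The output $\rho$ of $\Lambda$-Ball-Chains is a positive metric that $16$-represents every consistent positive metric of spread at most $\Lambda$.*

*Proof.* Suppose that $u,v\in B(y,x)$ are distinct. We can prepend $(y,x)$ to any chain from $\{u,v\}$, so $q(u,v)\le2q(x,y)$. For distinct $x,y,z$, one of the balls $B(y,x)$ and $B(y,z)$ contains both $x$ and $z$. Therefore Lemma 4.1 applies, and
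$$q/4\le\rho\le q.\tag{3}$$
In particular, $\rho$ is positive.

Now let $\delta$ be consistent and positive, with spread at most $\Lambda$. Inequality (1) is immediate if $z\in B(x,y)$. So assume that $x,y,z$ are distinct and $y\succ_xz$. By (3), it suffices to prove
$$\frac{\delta(x,z)}{\delta(x,y)}\le4\,\frac{q(x,z)}{q(x,y)}.\tag{4}$$

Take a chain $(u_i,v_i)_{i=0}^k$ from $\{x,y\}$ of largest value, and write $B_i=B(u_i,v_i)$. The diameter bound gives $\delta(u_i,v_i)\le2^i\delta(x,y)$. We also have $\delta(x,u_0)\le\delta(x,y)$ and $u_{i+1}\in B_i$. By induction, every point of $B_i$ is therefore within distance $2^{i+1}\delta(x,y)$ of $x$. Let $S=B(x,z)\setminus\{z\}$, and note that $x,y\in S$. We distinguish two cases.

**Case 1: every $B_i$ is contained in $S$.** Then $q(x,y)\le\Lambda^{|S|}$. The chain consisting of $(x,z)$ alone gives $q(x,z)\ge\Lambda^{|S|+1}$. So (4) follows from the bound on the spread.

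**Case 2: some $B_j$ is not contained in $S$.** Take the smallest such $j$. Every point outside $S$ is at distance at least $\delta(x,z)$ from $x$, so
$$\delta(x,z)\le2^{j+1}\delta(x,y).$$
By the choice of $j$, both $u_j$ and $v_j$ lie in $S$. Hence $(x,z),(u_j,v_j),\dots,(u_k,v_k)$ is a chain with $k-j+1$ steps, and
$$q(x,z)\ge2^{j-1}q(x,y).$$
These two inequalities give (4). $\square$

### 4.2 Choosing a Robust Matching

Fix a positive metric $\rho$. All lengths in this subsection refer to $\rho$.

We begin with a way of composing a solution $M$ with a matching $N$. From a required point $v_0$ that $N$ leaves uncovered, follow the alternating path
$$v_0,\quad v_1=M(v_0),\quad v_2=N(v_1),\quad v_3=M(v_2),\quad\dots$$
The points with even index are required, so $M$ covers them. The path therefore ends at a point $v_{2m+1}$ that $N$ leaves uncovered. We call the admissible pair $\{v_0,v_{2m+1}\}$ the *representative* of the path.

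Let $M\oplus N$ consist of $N$ together with all these representatives. The paths are components of the symmetric difference of $M$ and $N$, so $M\oplus N$ is a solution. The edges of $N\setminus M$ are called *new*.

**Lemma 4.3.** *Let $f:X\to\mathbb R_{\ge0}$ be $1$-Lipschitz, and let $D(x,y)=\min\{\rho(x,y),f(x)\}$. Then*
$$\mathrm{cost}_f(M\oplus N)\le\mathrm{cost}_f(M)+\sum_{v\in R\text{ on a new edge}}\big(D(v,N(v))+D(N(v),v)\big).$$

*Proof.* Since $f(x)\le\rho(x,y)+f(y)$, we have $D(x,z)\le D(x,y)+D(y,z)$ for all $x,y,z$. Along a path as above, this gives
$$D(v_0,v_{2m+1})\le\sum_{i=0}^mD(v_{2i},M(v_{2i}))+\sum_{i=1}^mD(N(v_{2i}),v_{2i}).$$
In $M\oplus N$, the point $v_0$ pays the left side, and each $v_{2i}$ with $i\ge1$ pays $D(v_{2i},N(v_{2i}))$. This proves the inequality restricted to $v_0,v_2,\dots,v_{2m}$.

These sets of even-indexed points are disjoint for different starting points $v_0$. Indeed, a path is followed twice only in the roommates variant, once from each end, and the two sets are then complementary. Every remaining required point $v$ either keeps its edge of $M$, or lies on a new edge and pays $D(v,N(v))$. $\square$

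The mechanism applies this composition from the largest scale to the smallest. Let $\Delta$ and $\rho_{\min}$ be the largest and the smallest distance between distinct points. Set $t_j=2^{-j}\Delta$, and let $J$ be the least integer with $14t_J\le\rho_{\min}$.

> **Acceptable-Rematching**
>
> 1. Start from an arbitrary solution $M_{-1}$.
> 2. For $j=0,\dots,J$, choose a matching $N_j$ of minimum total charge and set $M_j=M_{j-1}\oplus N_j$. The charge of a point $v\in R$ under a matching $N$ is
>    - $\rho(v,N(v))$, if its edge belongs to $M_{j-1}$;
>    - $2\rho(v,N(v))$, if its edge is new;
>    - $t_j$, if it is uncovered.
> 3. Output $M_J$.

Each round is one maximum-weight matching computation. The factor $2$ makes the current edges acceptable unless their replacements are much shorter.

**Theorem 4.4.** *The output of Acceptable-Rematching is $189$-robust.*

We need some notation for the proof. For $v\in R$ and a solution $P$, define:

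- $a_j(v)=\rho(v,N_j(v))$ if $N_j$ covers $v$, and $a_j(v)=t_j$ otherwise;
- $\nu_j(v)=a_j(v)$ if $v$ lies on an edge of $N_j\setminus M_{j-1}$, and $\nu_j(v)=0$ otherwise;
- $b_j^P(v)=\min\{\rho(v,P(v)),t_j\}$.

All three functions are zero outside $R$, and we extend them to sets by summation. The charge of $v$ under $N_j$ is $a_j(v)+\nu_j(v)$. Every edge of $N_j$ has length at most $t_j$, since otherwise deleting it would lower the total charge. As $N_j\subseteq M_j$, it follows that
$$\min\{\rho(v,M_j(v)),t_j\}\le a_j(v)\le t_j\qquad\text{for all }v\in R.\tag{5}$$

Let $G_j^P$ be the multigraph on $X$ formed by $N_j$ and the edges of $P$ of length at most $t_j$. Let $\partial_j^P(Z)$ be the number of its edges with exactly one endpoint in $Z$.

**Lemma 4.5.** *For every solution $P$ and every $Z\subseteq X$,*
$$a_j(Z)+\nu_j(Z)\le2\,b_j^P(Z)+t_j\,\partial_j^P(Z).$$
*If $P=M_{j-1}$, the coefficient $2$ can be replaced by $1$.*

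*Proof.* Let $N'$ consist of the edges of $P$ of length at most $t_j$ that lie inside $Z$, together with the edges of $N_j$ that are disjoint from $Z$.

A required point outside $Z$ has the same charge under $N'$ as under $N_j$, unless its edge of $N_j$ enters $Z$. A required point $v\in Z$ has charge at most $2b_j^P(v)$ under $N'$, or at most $b_j^P(v)$ if $P=M_{j-1}$, unless its edge of $P$ has length at most $t_j$ and leaves $Z$. There are at most $\partial_j^P(Z)$ exceptional points in total, and each is charged $t_j$ under $N'$. The claim follows from the minimality of $N_j$. $\square$

Next, we group the points into small districts, in each of which $N_j$ is nearly optimal.

**Lemma 4.6.** *For every round $j$ and every solution $P$, the set $X$ can be partitioned into districts $Z$ of diameter at most $10t_j$ that satisfy $a_j(Z)\le5b_j^P(Z)$.*

*Proof.* We drop $j$ and $P$ from the notation. The components of $G$ are paths and cycles. Give each point the weight $a(v)+b(v)\le2t$.

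A component of weight less than $4t$ becomes one district. It has $\partial(Z)=0$, so Lemma 4.5 gives $a(Z)\le2b(Z)$.

Traverse any other component in order, closing a district as soon as its weight reaches $4t$. Add any leftover points to the last district. Each resulting district is connected in $G$, has weight in $[4t,10t)$, and has $\partial(Z)\le2$. By Lemma 4.5,
$$a(Z)\le2b(Z)+2t\le2b(Z)+\tfrac12\big(a(Z)+b(Z)\big),$$
so $a(Z)\le5b(Z)$.

Finally, every edge of $G$ has a required endpoint, at which its length is counted by $a$ or by $b$. The edges inside a district thus have total length at most $a(Z)+b(Z)<10t$, and this bounds the diameter. $\square$

We can now prove that the output is robust.

*Proof of Theorem 4.4.* Fix a cap $r$ and a solution $P$. We may assume that $r\le\Delta$, since $\min\{r,\Delta\}$ is a cap that gives the same costs. Define
$$L_j=\{v\in X:2t_j\le r(v)\le14t_j\},\qquad A_j=a_j(L_j),\qquad A=\sum_{j=0}^JA_j.$$

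**Step 1: points whose cap is near the current scale.** The cap varies by at most $t_j$ on a district of Lemma 4.6. So every point $v$ of a district that meets $L_j$ satisfies $t_j\le r(v)\le15t_j$. If such a point is required, then $b_j^P(v)\le\min\{\rho(v,P(v)),r(v)\}$. A given point satisfies $t_j\le r(v)\le15t_j$ for at most four values of $j$. Summing over districts and rounds, we obtain
$$A\le20\,\mathrm{cost}_r(P).\tag{6}$$

**Step 2: new edges at points whose cap is above the current scale.** We choose thresholds $\theta_j\in[5t_j,6t_j]$ and set $Z_j=\{v:r(v)>\theta_j\}$. Any choice of $\theta_0$ gives $Z_0=\varnothing$.

For $j\ge1$, first draw $\theta_j$ uniformly at random. An edge of $G_j^{M_{j-1}}$ of length $\ell\le t_j$ has exactly one endpoint in $Z_j$ with probability at most $\ell/(10t_j)$. This probability is zero unless both endpoints have caps in $[4t_j,7t_j]$, in which case both lie in $L_j\cap L_{j-1}$.

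Let $v$ be a required endpoint of such an edge. If the edge comes from $N_j$, then $\ell=a_j(v)$. If it comes from $M_{j-1}$, then $\ell\le a_{j-1}(v)$ by (5). We can therefore fix $\theta_j$ so that
$$t_j\,\partial_j^{M_{j-1}}(Z_j)\le\tfrac1{10}(A_j+A_{j-1}).$$

By (5), we have $b_j^{M_{j-1}}\le a_{j-1}$ pointwise. Moreover, $Z_j\setminus Z_{j-1}\subseteq L_{j-1}$. Lemma 4.5, applied to the solution $M_{j-1}$, now yields
$$a_j(Z_j)+\nu_j(Z_j)\le a_{j-1}(Z_{j-1})+A_{j-1}+\tfrac1{10}(A_j+A_{j-1}).$$
When we sum over $j=1,\dots,J$, the terms $a_j(Z_j)$ telescope, and so
$$\sum_{j=1}^J\nu_j(Z_j)\le\tfrac65A.\tag{7}$$

**Step 3: composing the rounds.** We introduce the cap gradually, by setting
$$f_j(v)=\min\big\{r(v),\ 2\max\{r(v)-7t_j,\,0\}\big\}.$$
This function is $1$-Lipschitz. It vanishes where $r\le7t_j$, and it equals $r$ where $r\ge14t_j$. In particular, $f_0=0$.

For $j\ge1$, we have $0\le f_j-f_{j-1}\le7t_{j-1}$, and the difference vanishes outside $L_{j-1}$. Hence, by (5),
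$$\mathrm{cost}_{f_j}(M_{j-1})-\mathrm{cost}_{f_{j-1}}(M_{j-1})\le\sum_{v\in R\cap L_{j-1}}\min\{\rho(v,M_{j-1}(v)),\,7t_{j-1}\}\le7A_{j-1}.$$

Now apply Lemma 4.3 with $f=f_j$. If $v\notin Z_j$ lies on a new edge, then both endpoints of that edge have caps at most $6t_j+t_j/10$. So $f_j$ vanishes at both, and $v$ contributes nothing to the sum in the lemma. A point $v\in Z_j$ contributes at most $2\nu_j(v)$. Therefore,
$$\mathrm{cost}_{f_j}(M_j)\le\mathrm{cost}_{f_{j-1}}(M_{j-1})+7A_{j-1}+2\nu_j(Z_j).$$
Summing over $j$ and using (6) and (7), we get
$$\mathrm{cost}_{f_J}(M_J)\le\left(7+\tfrac{12}5\right)A\le188\,\mathrm{cost}_r(P).$$

Finally, a required point with $f_J(v)\ne r(v)$ has $r(v)<14t_J\le\rho_{\min}$. It thus contributes exactly $r(v)$ to $\mathrm{cost}_r$ in every solution, including $P$. Hence
$$\mathrm{cost}_r(M_J)\le\mathrm{cost}_{f_J}(M_J)+\mathrm{cost}_r(P)\le189\,\mathrm{cost}_r(P).\qquad\square$$

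### 4.3 Bounds on the Distortion

We now compose the two steps and remove the assumption on the spread.

> **Represent-and-Rematch**
>
> 1. Compute $\rho$ from the rankings by $\Lambda$-Ball-Chains, with $\Lambda=4\cdot10^6\,n$.
> 2. Output the solution $W$ that Acceptable-Rematching computes for $\rho$.

**Theorem 4.7.** *Represent-and-Rematch is deterministic, runs in polynomial time, and has distortion at most $4\cdot10^5$ in both the roommates and the bipartite variant.*

*Proof.* By (3), the spread of $\rho$ is at most $4\Lambda^n$, so there are $O(n\log n)$ rounds. All numbers involved have polynomially many bits. This gives the running time.

Let $\delta$ be any consistent metric and let $P$ be any solution. Fix $\tau>\mathrm{SC}(P\mid\delta)$. For $x\ne y$, define
$$\delta'(x,y)=\min\Big\{\max\Big\{\delta(x,y),\frac{\tau}{10n}\Big\},\ 4\cdot10^5\tau\Big\}.$$
This is a positive metric of spread at most $\Lambda$, and it is consistent with the same rankings. Also, $\mathrm{SC}(P\mid\delta')\le1.1\tau$. By Theorems 3.1, 4.2 and 4.4,
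$$\mathrm{SC}(W\mid\delta')\le1922\cdot189\cdot1.1\,\tau<4\cdot10^5\tau.$$
In particular, no edge of $W$ was truncated from above, so $\mathrm{SC}(W\mid\delta)\le\mathrm{SC}(W\mid\delta')$. Since $W$ does not depend on $\tau$, we can let $\tau$ decrease to $\mathrm{SC}(P\mid\delta)$. $\square$

We close the section with a lower bound.

**Theorem 4.8.** *In both variants, and for every even $n\geq4$, every ordinal mechanism has distortion at least $3-12/n$, even if it is randomized.*

*Proof.* Let $n=2k$ and $X=\{1,\dots,2k\}$. In the bipartite variant, let $R$ be the set of odd points. Solutions are then perfect matchings, and social cost is proportional to total length.

Call $2i$ and $2i+1$ *twins*, for $1\le i<k$. Each point $x$ ranks the points $y$ by $|x-y|$, breaking ties in favor of its twin. Two consistent metrics are:

- $\delta_1(x,y)=|x-y|$, with optimal total length $k$;
- $\delta_2$, which is $0$ between twins and $1$ between all other distinct points, with optimal total length $1$.

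A perfect matching with $m$ non-twin edges has length $m$ under $\delta_2$. Under $\delta_1$, parity forces it to cross each of the $k$ intervals $(2i-1,2i)$. Parity also forces it to cross the interval between any two twins matched to each other at least twice. Its length is thus at least $k+2(k-m)$.

If $\mathbb E[m]>3$, then $\delta_2$ gives distortion greater than $3$. Otherwise, $\delta_1$ gives distortion at least $3-6/k$. $\square$

## 5 Extension to One-Sided Matching

We now consider agents who must be assigned to items, where the items have capacities that suffice for all agents. Anshelevich and Zhu (2018) obtained distortion $3$ when the distances between items are known, by moving each agent to her favorite item. Combining their reduction with Theorem 4.7 shows that, for constant distortion, the rankings induced by these distances are enough. The resulting bound has the form $\alpha+\beta+\alpha\beta$ of the composition theorem for distributed voting, with $\alpha=1$.

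**Corollary 5.1.** *Suppose that we know the favorite item of every agent and, for every item, a ranking of the items by distance from it. Then there is a deterministic polynomial-time mechanism with distortion at most $1+2\gamma$, where $\gamma=4\cdot10^5$.*

*Proof.* Replace each item by as many copies as its capacity, up to the number of agents. Represent each agent $i$ by a required point located at her favorite item $y_i$.

Every point of this bipartite instance is located at an item. It can therefore rank all points by their locations, using the ranking of that item and placing itself first. These rankings are complete and consistent, so we can run Represent-and-Rematch on them.

Let $W$ be the resulting assignment, and let $P$ be an optimal one. Since $\delta(i,y_i)\le\delta(i,P(i))$, we have $\delta(y_i,P(i))\le2\delta(i,P(i))$. Hence
$$\sum_i\delta(i,W(i))\le\sum_i\delta(i,y_i)+\gamma\sum_i\delta(y_i,P(i))\le(1+2\gamma)\sum_i\delta(i,P(i)).\qquad\square$$

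## 6 Open Problems

We showed that complete rankings suffice for constant distortion in minimum-cost metric matching. The most immediate question is the optimal constant, as our bounds of $3$ and $4\cdot10^5$ are far apart.

Our results do not cover two-sided markets in which each participant ranks only the opposite side. The proof of Theorem 4.2 needs each point to compare any two others, and we do not know whether the distortion remains constant without this. They also do not cover one-sided matching with no information about the items. Finally, Theorem 4.2 and the decomposition (2) make no reference to matchings, so they may be useful for other ordinal minimization problems, such as Steiner forest.
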